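\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\T{{\mathbb T}}
\def\HH{{\mathbb H}}
\def\CP{{\mathbb C}P}
\def\e{\varepsilon}
\def\aa{{\bf a}}
\def\bb{{\bf b}}
\def\OO{\Omega^{\rm SO}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\MV}{\operatorname{MinVol}}

\begin{document}

\title{Minimal volume semi-norm and the gap conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove M.~Gromov's gap conjecture for the minimal volume in every dimension $m\geq 10$: there exist connected closed $m$-manifolds whose minimal volume is positive and arbitrarily small.
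The proof goes through the minimal volume semi-norm in oriented bordism, which we compare with the simplicial volume.
Our main tool shows that the stabilization process defining this semi-norm can be removed after multiplication by a fixed $8$-dimensional manifold.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This article is concerned with the least volume a closed manifold can have under a two-sided curvature bound, and with the behavior of this invariant near zero.
We approach the problem through functorial geometric semi-norms, as advocated by M.~Gromov~\cite{Gro99} and carried out for the volume entropy by I.~Babenko and S.~Sabourau~\cite{BS}.
Such semi-norms arise from a stabilization process, so they usually say little about an individual manifold.
We show that this process can be undone for the minimal volume, and we use this to answer a question of M.~Gromov in the negative.

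\medskip

Let $M$ be a closed smooth $m$-manifold.
The \emph{minimal volume} of~$M$, introduced in~\cite{Gro82}, is
\[
\MV(M)=\inf\{\vol(M,g) \mid |K_g|\leq 1\},
\]
where $K_g$ is the sectional curvature of the Riemannian metric~$g$.
Up to constants depending on~$m$, it bounds from above the Euler characteristic, the Pontryagin numbers, the simplicial volume~$\Vert M\Vert_\Delta$ and the $m$-th power of the minimal volume entropy.
All these invariants vanish once the minimal volume is below a threshold depending only on~$m$.
This is clear for the characteristic numbers, which are integers.
For the simplicial volume, it is the isolation theorem of~\cite[\S0.5]{Gro82}, and for the entropy it is proved in~\cite{BS2}.
The \emph{gap conjecture}, or \emph{critical volume conjecture}, predicts the same for the minimal volume itself, see~\cite{Gro82}, \cite{CR96}.

\begin{conjecture}[M.~Gromov] \label{conj:gap}
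There exists $\e_m>0$ such that every closed $m$-manifold~$M$ with $\MV(M)<\e_m$ satisfies $\MV(M)=0$.
\end{conjecture}

J.~Cheeger and M.~Gromov~\cite{CG90} proved that a closed manifold with $|K|\leq 1$ and small enough volume carries an $F$-structure of positive rank.
They also proved that a \emph{polarized} $F$-structure of positive rank forces the minimal volume to vanish~\cite[Theorem~3.1]{CG86}.
This settles the conjecture for $m=3$, while the case $m=2$ follows from the Gauss--Bonnet formula.
The case $m=4$ is due to X.~Rong~\cite{Ron93}.
In arbitrary dimension, J.~Cheeger and X.~Rong~\cite{CR96} obtained a polarized $F$-structure when the volume is small in terms of the dimension \emph{and the diameter}.
To our knowledge, the conjecture has remained open in every dimension $m\geq 5$.

\medskip

Our main result shows that it fails in high dimension.

\begin{theorem} \label{theo:main}
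For every $m\geq 10$, there exists a constant $C_m>1$ such that, for every $t>0$, some orientable connected closed smooth $m$-manifold~$M$ satisfies
\[
t\leq \MV(M)\leq C_m\, t.
\]
In particular, Conjecture~\ref{conj:gap} is false in every dimension $m\geq 10$.
\end{theorem}

Together with~\cite[Theorem~3.1]{CG86}, this shows that the diameter bound in~\cite{CR96} cannot be dropped.

\begin{corollary}
For every $m\geq 10$, there exist connected closed Riemannian $m$-manifolds with $|K|\leq 1$ and arbitrarily small volume which admit no polarized $F$-structure of positive rank.
\end{corollary}

The proof takes place in oriented bordism.
Let $X$ be a path-connected topological space and $\bb\in\OO_m(X)$.
Define
\[
\MV(\bb)=\inf_{(M,f)}\MV(M),
\]
where $f:M\to X$ runs over the maps from oriented closed $m$-manifolds, connected or not, representing~$\bb$.
Disjoint unions show that this functional is sub-additive.
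We can therefore define the \emph{minimal volume semi-norm}
\begin{equation} \label{eq:seminorm}
\Vert\bb\Vert_V=\lim_{q\to\infty}\frac{\MV(q\,\bb)}{q}.
\end{equation}
For a partition $I=(i_1,\dots,i_r)$, possibly empty, let $|I|=i_1+\dots+i_r$ and let $p_I=p_{i_1}\cdots p_{i_r}$ be the corresponding product of rational Pontryagin classes.
The homology classes
\[
\bb_I=f_*\big(p_I(M)\cap[M]\big)\in H_{m-4|I|}(X;\Q)
\]
depend only on~$\bb$.
In particular, $\bb_\emptyset=f_*([M])$.
We denote by $\Vert\cdot\Vert_\Delta$ the simplicial volume, or $\ell_1$-semi-norm, in real homology.

\begin{theorem} \label{theo:equiv}
For every~$m$, there exist positive constants $c_m$ and~$C_m$ such that every class $\bb\in\OO_m(X)$ satisfies
\[
c_m\sum_I\Vert\bb_I\Vert_\Delta\leq\Vert\bb\Vert_V\leq C_m\sum_I\Vert\bb_I\Vert_\Delta .
\]
\end{theorem}

This is the counterpart for the sectional curvature of the main theorem of~\cite{BS}, and it rests on known arguments.
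The lower bound is due to M.~Gromov~\cite{Gro82}.
The upper bound follows from A.~Gaifullin's realization of cycles~\cite{Gai13}, used as in~\cite{BS}.

\medskip

N.~Heuer and C.~L\"oh~\cite{HL} showed that integral homology classes can have arbitrarily small positive simplicial volume.
As observed in~\cite{BS} for the entropy, a semi-norm equivalent to the simplicial volume then has no gap either.
This does not touch Conjecture~\ref{conj:gap}.
Indeed, by the isolation theorem, $\MV(\bb)$ is bounded away from zero as soon as $\Vert\bb_\emptyset\Vert_\Delta>0$, however small $\Vert\bb\Vert_V$ may be.
The following result, which is the core of the article, gets around this obstruction.

\begin{theorem} \label{theo:destab}
There exist an oriented closed $8$-manifold~$P$ with $p_2[P]=2$ and, for every $k\geq 2$, a constant $C_k$ with the following property.
For every path-connected space~$X$, every $\bb\in\OO_k(X)$ and every $\e>0$, the class $[P]\times\bb\in\OO_{k+8}(X)$ is represented by a connected manifold~$M$ with
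\[
\MV(M)\leq C_k\,\Vert\bb\Vert_V+\e .
\]
\end{theorem}

On the multiples of~$[P]$, this determines the minimal volume, with no stabilization, up to a dimensional constant.

\begin{corollary} \label{coro:destab}
For every $k\geq 2$, there exist positive constants $c_k$ and~$C_k$ such that every class $\bb\in\OO_k(X)$ satisfies
\[
c_k\sum_I\Vert\bb_I\Vert_\Delta\leq\MV([P]\times\bb)\leq C_k\sum_I\Vert\bb_I\Vert_\Delta .
\]
\end{corollary}

The manifold~$P$ is a $\CP^2$-bundle over the $4$-torus.
It has an $F$-structure of positive rank and a nonzero Pontryagin number, a phenomenon first exhibited by T.~Januszkiewicz, see~\cite{CG86}.
What we exploit is the action of ${\rm SL}_2(\Z)$ on~$P$.
By the Rokhlin lemma, for every~$q$, almost all of~$P$ is filled by $q$ translates of a single domain, and we can make these translates isometric with curvature and volume bounded independently of~$q$.
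In a product $P\times B'$, these $q$ domains can then be traded for a single one, multiplied by an economical representative of~$q\,[B']$.
The Rokhlin lemma has been applied to simplicial volume before, for other purposes, see~\cite{Sau09}.
The way we rescale the base and the fibers of a torus fibration is familiar from the semi-flat metrics of mirror symmetry~\cite{SYZ}.

\medskip

Here is the plan of the article.
Section~\ref{sec:seminorm} contains the proof of Theorem~\ref{theo:equiv}.
In Section~\ref{sec:P}, we construct the manifold~$P$ and decompose it into isometric domains.
Theorem~\ref{theo:destab} and Corollary~\ref{coro:destab} are proved in Section~\ref{sec:destab}.
In Section~\ref{sec:gap}, we construct explicit classes of small positive semi-norm and deduce Theorem~\ref{theo:main}.
The proof of Theorem~\ref{theo:main} uses neither~\cite{Gai13} nor~\cite{HL}.

\section{Minimal volume semi-norm and simplicial volume} \label{sec:seminorm}

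The purpose of this section is to compare $\Vert\cdot\Vert_V$ with the simplicial volume.
All manifolds are smooth and $X$ is a path-connected topological space.

\subsection{Preliminaries}

The functional $\Vert\cdot\Vert_V$ is sub-additive and satisfies $\Vert q\,\bb\Vert_V=|q|\,\Vert\bb\Vert_V$ for every $q\in\Z$.
Hence it vanishes on torsion classes and extends to a semi-norm on $\OO_m(X)\otimes\Q$.
Moreover, $\Vert\bb\Vert_V\leq\MV(\bb)$.
By convention, the volume of a $0$-manifold is its cardinality.

If two metrics satisfy $|K|\leq\Lambda$, so does their Riemannian product.
Thus, for every $Q\in\OO_*({\rm pt})\otimes\Q$,
\begin{equation} \label{eq:product}
\Vert Q\times\bb\Vert_V\leq\Vert Q\Vert_V\,\Vert\bb\Vert_V .
\end{equation}

We will use the classical description of rational bordism, see~\cite{CF}.

\begin{proposition} \label{prop:thom}
The map $\bb\mapsto(\bb_I)_I$ induces an isomorphism
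\[
\OO_m(X)\otimes\Q\simeq\bigoplus_I H_{m-4|I|}(X;\Q).
\]
Furthermore, $\OO_*({\rm pt})\otimes\Q$ is a polynomial ring.
\end{proposition}

\begin{lemma} \label{lem:product}
Let $Q$ be an oriented closed $4i$-manifold and let $\bb\in\OO_k(X)$ be represented by $f:B\to X$.
If $|J|=i$, then
\[
([Q]\times\bb)_J=p_J[Q]\;\bb_\emptyset .
\]
If $|J|\neq i$ and the rational Pontryagin classes of~$B$ vanish, then $([Q]\times\bb)_J=0$.
\end{lemma}

\begin{proof}
The projection $Q\times B\to B$ kills $H_r(Q;\Q)\otimes H_*(B;\Q)$ for $r>0$.
So the only terms of $p_J(Q\times B)$ which contribute are those of degree~$4i$ on the factor~$Q$.
If $|J|=i$, the only such term is $p_J(Q)\times 1$.
Under the second assumption, $p_J(Q\times B)=p_J(Q)\times 1$ has no such term.
\end{proof}

\subsection{Lower bound on the minimal volume}

A \emph{$k$-cochain} on a group~$\Gamma$ is a function $c:\Gamma^{k+1}\to\R$ invariant under the diagonal action of~$\Gamma$.
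Let $h:M\to K(\Gamma,1)$ be the classifying map of a connected closed manifold~$M$ with fundamental group~$\Gamma$.
By the duality principle and the mapping theorem of~\cite{Gro82}, every $\aa\in H_k(M;\R)$ satisfies
\begin{equation} \label{eq:dual}
\Vert\aa\Vert_\Delta=\sup\big\{\langle h^*[c],\aa\rangle \mid c \text{ is a $k$-cocycle on } \Gamma,\ \Vert c\Vert_\infty\leq 1\big\}.
\end{equation}

The next estimate is due to M.~Gromov~\cite{Gro82}.
Since the positivity in Theorem~\ref{theo:main} depends on it, we recall its proof, which is his smoothing argument.

\begin{proposition} \label{prop:lower}
There exists a constant $A_m$ such that every class $\bb\in\OO_m(X)$ and every partition~$I$ satisfy
\[
\Vert\bb_I\Vert_\Delta\leq A_m\,\Vert\bb\Vert_V .
\]
\end{proposition}

\begin{proof}
The simplicial volume is a homogeneous functorial semi-norm.
So it is enough to show that
\begin{equation} \label{eq:lower}
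\Vert p_I(M)\cap[M]\Vert_\Delta\leq A_m\vol(M,g)
\end{equation}
for every oriented connected closed Riemannian $m$-manifold $(M,g)$ with $|K|\leq 1$.
We can assume that $m\geq 2$, the other cases being obvious.
Let $k=m-4|I|$ and $\Gamma=\pi_1(M)$.

Fix a point~$o$ in the universal covering~$\widetilde M$ and a smooth function $\rho:\widetilde M\to\R$ with $|\rho-{\rm dist}(o,\cdot)|\leq 1$ and $|d\rho|\leq 2$.
By Bishop's inequality, the number of points of the orbit~$\Gamma o$ in a ball of radius~$r$ is $O(e^{(m-1)r})$, uniformly in the center.
Hence the series
\[
\Psi=\sum_{\gamma\in\Gamma}e^{-m\,\rho\circ\gamma^{-1}}
\]
converges uniformly to a positive $\Gamma$-invariant function.
Let $\chi:\R\to[0,1]$ be a smooth function equal to~$1$ on $(-\infty,r]$ and to~$0$ on $[r+1,\infty)$, with $|\chi'|\leq 2$.
The function $\psi=\chi(\rho)\,e^{-m\rho}$ has compact support and satisfies $|d\psi|\leq 2(m+2)\,e^{-m\rho}$.
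For $r$ large enough, the sum $\Sigma=\sum_\gamma\psi\circ\gamma^{-1}$ is at least~$\Psi/2$.
The functions $\mu_\gamma=(\psi\circ\gamma^{-1})/\Sigma$ then form an equivariant locally finite partition of unity, with
\[
\sum_\gamma|d\mu_\gamma|\leq\frac{2}{\Sigma}\sum_\gamma|d(\psi\circ\gamma^{-1})|\leq 8(m+2).
\]

To a $k$-cochain~$c$ on~$\Gamma$, associate the $k$-form
\[
\omega(c)=\sum_{\gamma_0,\dots,\gamma_k}c(\gamma_0,\dots,\gamma_k)\,\mu_{\gamma_0}\,d\mu_{\gamma_1}\wedge\dots\wedge d\mu_{\gamma_k}.
\]
It is $\Gamma$-invariant, so it descends to~$M$.
The relations $\sum\mu_\gamma=1$ and $\sum d\mu_\gamma=0$ give $d\omega(c)=\omega(\delta c)$.
This is the usual Whitney map, which induces~$h^*$ in cohomology.
Therefore, if $c$ is a cocycle with $\Vert c\Vert_\infty\leq 1$, the class $h^*[c]$ is represented by a closed form of pointwise norm at most $(8m+16)^k$.

Since $|K|\leq 1$, the Chern--Weil form representing $p_I(M)$ is also pointwise bounded in terms of~$m$.
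Integrating the product of these two forms over~$M$ and using~\eqref{eq:dual}, we obtain~\eqref{eq:lower}.
\end{proof}

\subsection{Upper bound on the minimal volume semi-norm}

Let $M_0^j$ be the isospectral manifold of real symmetric tridiagonal matrices of size $j+1$.
It is an orientable closed $j$-manifold.
Being a small cover pulled back from the linear model, it is stably parallelizable, see~\cite{DJ}.
We need the following quantitative form of A.~Gaifullin's theorem~\cite{Gai13}, which is established in the proof of the upper bound on the volume entropy semi-norm in~\cite[\S4]{BS}.

\begin{theorem} \label{theo:gaifullin}
For every $j\geq 2$, there exists a constant $A'_j$ with the following property.
For every $\aa\in H_j(X;\Z)$ and every $\e>0$, there exist an $r$-sheeted covering $\widehat M_0\to M_0^j$, a map $f:\widehat M_0\to X$ and a positive integer~$\ell$ such that
\[
f_*([\widehat M_0])=\ell\,\aa \qquad\text{and}\qquad r\leq A'_j\,\ell\,(\Vert\aa\Vert_\Delta+\e).
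\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{theo:equiv}]
The lower bound follows from Proposition~\ref{prop:lower}.

For $\aa\in H_j(X;\Q)$, let $s(\aa)\in\OO_j(X)\otimes\Q$ be the class with $s(\aa)_\emptyset=\aa$ and $s(\aa)_I=0$ for $I\neq\emptyset$, see Proposition~\ref{prop:thom}.
A multiple of~$s(\aa)$ is represented by a manifold with vanishing rational Pontryagin classes, namely by points if $j=0$, by circles if $j=1$, and by the covering~$\widehat M_0$ of Theorem~\ref{theo:gaifullin} if $j\geq 2$.
Since $\MV(S^1)=0$ and $\MV(\widehat M_0)\leq r\,\MV(M_0^j)$, we derive
\begin{equation} \label{eq:s}
\Vert s(\aa)\Vert_V\leq A''_j\,\Vert\aa\Vert_\Delta
\end{equation}
for some constant~$A''_j$ depending only on~$j$.

Let $(Q_I)$ be the basis of $\OO_*({\rm pt})\otimes\Q$ dual to the Pontryagin numbers~$p_I$.
By Proposition~\ref{prop:thom} and Lemma~\ref{lem:product}, we have
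\begin{equation} \label{eq:decomposition}
\bb=\sum_I Q_I\times s(\bb_I)
\end{equation}
in $\OO_m(X)\otimes\Q$.
The upper bound now follows from~\eqref{eq:product} and~\eqref{eq:s}.
\end{proof}

\section{An eight-dimensional manifold with many isometric domains} \label{sec:P}

In this section, we define the manifold~$P$ and a family of metrics on it with uniformly bounded curvature and volume.
We then choose the parameters so that almost all the volume is carried by a prescribed number of isometric domains.

\subsection{The manifold \texorpdfstring{$P$}{P}}

Let $\T=\R^2/\Z^2$, with its standard area form.
Denote by $\langle\cdot,\cdot\rangle$ the standard pairing on~$\R^2$.
For $b\in\Z^2$ and $x\in\T$, the number $\langle b,x\rangle$ is well defined in~$\R/\Z$.
The circle $\R/\Z$ acts on~$\CP^2$ by
\[
\tau\cdot[z_0:z_1:z_2]=[e^{2\pi i\tau}z_0:z_1:z_2].
\]
This action preserves the Fubini--Study metric.
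Denote by~$\xi$ the vector field which generates it.

\begin{definition}
Given a smooth map $\theta:\T\to\T$, let $P_\theta$ be the quotient of $\T\times\R^2\times\CP^2$ by the action of~$\Z^2$ defined as
\begin{equation} \label{eq:action}
b\cdot(x,y,z)=\big(x,\ y+b,\ \langle b,\theta(x)\rangle\cdot z\big).
\end{equation}
Let $\pi:P_\theta\to\T$ be the projection onto the first factor.
We set $P=P_{\rm id}$.
\end{definition}

The bundle $P_\theta\to\T$ is the pull-back of $P\to\T$ under~$\theta$.
Thus, if $\theta$ is homotopic to the identity, $P_\theta$ is diffeomorphic to~$P$.
We orient these manifolds by the form $dx_1\wedge dy_1\wedge dx_2\wedge dy_2$ and the complex orientation of~$\CP^2$.
The diffeomorphism then preserves the orientation.

\begin{lemma} \label{lem:p2}
We have $p_2[P]=2$.
\end{lemma}

\begin{proof}
The manifold~$P$ is the $\CP^2$-bundle over $T^4=\T\times\R^2/\Z^2$ associated with the circle bundle obtained by replacing~$\CP^2$ with~$\R/\Z$ in~\eqref{eq:action}.
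This circle bundle has the connection form $d\tau-\langle y,dx\rangle$, whose differential is $dx_1\wedge dy_1+dx_2\wedge dy_2$.
Hence $P$ is the projectivization of $L\oplus\C^2$, where $L$ is a line bundle whose first Chern class~$e$ satisfies $e^2[T^4]=2$.

Let $u$ be the first Chern class of the dual of the tautological line bundle over~$P$.
The tangent bundle of~$P$ is stably the sum of three line bundles with first Chern classes $u+e$, $u$ and~$u$, and we have $(u+e)\,u^2=0$.
Therefore,
\[
p_2(P)=2u^2(u+e)^2+u^4=u^4=e^2u^2 .
\]
Since $u^2$ evaluates to~$1$ on the fiber, the result follows.
\end{proof}

\subsection{Metrics with bounded curvature and volume}

Let $\gamma$ be a Riemannian metric on~$\T$.
For $x\in\T$, we regard $\gamma_x$ as an inner product on~$\R^2$.
Let $h_x$ be the inner product dual to~$\gamma_{\theta(x)}$ under the standard pairing.
For $R>0$, consider the following metric on $\T\times\R^2\times\CP^2$:
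\begin{equation} \label{eq:gR}
g_R=R^2\,\gamma_x(dx,dx)+R^{-2}\,h_x(dy,dy)+\big|\,dz-\langle y,d\theta\rangle\,\xi\,\big|^2 .
\end{equation}
The last term assigns to a tangent vector $(\dot x,\dot y,\dot z)$ at $(x,y,z)$ the squared Fubini--Study norm of $\dot z-\langle y,d\theta_x(\dot x)\rangle\,\xi(z)$.

Under the map~\eqref{eq:action}, the form $\langle y,d\theta\rangle$ increases by $\langle b,d\theta\rangle$.
Up to an isometry of~$\CP^2$, the form~$dz$ increases by $\langle b,d\theta\rangle\,\xi$.
So $g_R$ is invariant and descends to~$P_\theta$.
The same computation applies to every $b\in\R^2$, once $\theta$ is locally lifted to~$\R^2$.
Hence every point has a neighborhood isometric to a neighborhood of a point with $y=0$.

\begin{lemma} \label{lem:curvature}
There exists a universal constant $\Lambda\geq 1$ with the following property.
If the map $\theta:(\T,\gamma)\to(\T,\gamma)$ is $2$-Lipschitz, then $|K_{g_R}|\leq\Lambda$ for every $R$ large enough, depending on $\gamma$ and~$\theta$.
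\end{lemma}

\begin{proof}
It is enough to consider the points $(x,0,z)$.
Choose linear isometries $\alpha$ and~$\beta$ from the Euclidean plane onto $(\R^2,\gamma_x)$ and $(\R^2,h_x)$.
Consider the parametrization
\[
(u,v,z)\longmapsto(x+\alpha u/R,\ R\,\beta v,\ z).
\]
Writing $x'=x+\alpha u/R$, the pull-back of~$g_R$ is
\[
\gamma_{x'}(\alpha\,du,\alpha\,du)+h_{x'}(\beta\,dv,\beta\,dv)+\big|\,dz-\langle\beta v,d\theta_{x'}(\alpha\,du)\rangle\,\xi\,\big|^2 .
\]
The data $\gamma$, $h$ and~$\theta$ are smooth on the compact torus, and $\alpha$ and~$\beta$ are bounded independently of~$x$.
Thus, as $R$ goes to infinity, this metric converges in the $C^2$-topology on $\{|u|\leq 1,\ |v|\leq 1\}\times\CP^2$, uniformly in~$x$, to
\[
g^S=|du|^2+|dv|^2+\big|\,dz-\langle v,S\,du\rangle\,\xi\,\big|^2,
\]
where $S=\beta^{\,T}\circ d\theta_x\circ\alpha$.
Since $h_x$ is dual to~$\gamma_{\theta(x)}$, the operator norm of~$S$ is that of $d\theta_x:(\R^2,\gamma_x)\to(\R^2,\gamma_{\theta(x)})$.
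Hence $\Vert S\Vert\leq 2$.

The metrics $g^S$ with $\Vert S\Vert\leq 2$ form a compact family which depends neither on~$\gamma$ nor on~$\theta$.
Their sectional curvatures along $\{u=v=0\}$ are bounded in absolute value by a universal constant~$\Lambda_0$.
The lemma holds with $\Lambda=\Lambda_0+1$.
\end{proof}

The projection $\pi:(P_\theta,g_R)\to(\T,R^2\gamma)$ is a Riemannian submersion.
The fiber over~$x$ has volume $R^{-2}(\det\gamma_{\theta(x)})^{-1/2}\vol(\CP^2)$.
So, for every Borel set $Z\subseteq\T$,
\begin{equation} \label{eq:volume}
\vol(\pi^{-1}(Z),g_R)=\vol(\CP^2)\int_Z\left(\frac{\det\gamma_x}{\det\gamma_{\theta(x)}}\right)^{1/2}dx_1\,dx_2 ,
\end{equation}
which does not depend on~$R$.
On the other hand, the preimage of a fixed smooth closed curve $\sigma\subseteq\T$ is a hypersurface of volume
\begin{equation} \label{eq:hypersurface}
\vol(\pi^{-1}(\sigma),g_R)=O(1/R).
\end{equation}

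\subsection{Decomposition into isometric domains}

By a \emph{domain}, we mean a compact submanifold of codimension zero with smooth boundary, not necessarily connected.

\begin{proposition} \label{prop:domains}
There exists a constant $v_0$ with the following property.
For every integer $q\geq 2$ and every $\delta>0$, there exist a metric on~$P$ with $|K|\leq 1$ and $\vol(P)\leq v_0$, and disjoint nonempty domains $N_1,\dots,N_q\subseteq P$, such that
\begin{enumerate}
\item the metric is a Riemannian product on a two-sided collar of each~$\partial N_i$; \label{d1}
\item for every~$i$, there is an orientation-preserving isometry $N_1\to N_i$; \label{d2}
\item the complement of $N_1\cup\dots\cup N_q$ has volume at most~$\delta$; \label{d3}
\item the hypersurface $\partial N_1$ has volume at most~$\delta$. \label{d4}
\end{enumerate}
\end{proposition}

\begin{proof}
Let $v_0=2\Lambda^4\vol(\CP^2)$.
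We can assume that $\delta<v_0$.

Consider the automorphism $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ of~$\T$.
It preserves the area and has only countably many periodic points.
By the Rokhlin lemma, see~\cite{Hal}, there exists a Borel set $Z\subseteq\T$ such that $Z,AZ,\dots,A^{q-1}Z$ are disjoint and their union has area greater than $1-\delta/v_0$.
By inner regularity, we can assume that $Z$ is compact.
Choose an open neighborhood~$U$ of~$Z$ such that the sets $A^iU$, with $0\leq i<q$, have disjoint closures.
Choose also a domain~$D$ with $Z\subseteq D\subseteq U$, and a two-sided collar $\partial D\times[-1,1]\subseteq U$ of~$\partial D$, with coordinates $(s,r)$.

Take a metric on~$\T$ which is a product $ds^2+dr^2$ on this collar.
Transport it under~$A^i$ from a neighborhood of~$\overline U$ to a neighborhood of~$A^i\overline U$, and glue with a partition of unity.
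We obtain a metric~$\gamma$ on~$\T$ which is a product on the collar and for which every map $A^i:U\to A^iU$, with $0\leq i<q$, is an isometry.

For $0<\eta<1$, let $\chi$ be a smooth odd function which vanishes near~$0$ and satisfies $0\leq\chi'\leq 2$ and $\chi(r)=r$ for $|r|\geq\eta$.
Define $\theta:\T\to\T$ as follows.
On the collar, let $\theta(s,r)=(s,\chi(r))$.
On the image of the collar under~$A^i$, let $\theta$ be the conjugate of this map by~$A^i$.
Elsewhere, let $\theta$ be the identity.
The map~$\theta$ is smooth, homotopic to the identity and $2$-Lipschitz for~$\gamma$.
It preserves~$U$ and satisfies $\theta\circ A^i=A^i\circ\theta$ on~$U$ for $0\leq i<q$.
It moves points by a $\gamma$-distance at most~$\eta$.
We fix $\eta$ small enough for the integrand in~\eqref{eq:volume} to be at most~$2$.

Endow $P\simeq P_\theta$ with the metric~$\Lambda\,g_R$, and let $N_{i+1}=\pi^{-1}(A^iD)$ for $0\leq i<q$.
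For $R$ large enough, Lemma~\ref{lem:curvature} gives $|K|\leq 1$, and the estimate~\eqref{eq:hypersurface} gives~\eqref{d4}.
By~\eqref{eq:volume}, the volume of the preimage of a Borel subset of~$\T$ is at most $v_0$ times its area.
This gives $\vol(P)\leq v_0$ and~\eqref{d3}.

Near $\partial D$, the map~$\theta$ does not depend on~$r$.
So neither do the action~\eqref{eq:action} and the inner product~$h_x$, and the form $\langle y,d\theta\rangle$ has no component along~$dr$.
Since $\gamma=ds^2+dr^2$, the metric~\eqref{eq:gR} is a Riemannian product near~$\partial N_1$.

Finally, for $0\leq i<q$, let $F=A^i$ and denote by~$F^*$ the inverse of its transpose.
Consider the map
\[
(x,y,z)\longmapsto(Fx,\ F^*y,\ z),\qquad x\in U.
\]
We have $\langle F^*b,\theta(Fx)\rangle=\langle b,\theta(x)\rangle$.
So this map descends to a diffeomorphism from $\pi^{-1}(U)$ onto $\pi^{-1}(FU)$, which preserves the orientation because $\det F=1$.
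It preserves the first two terms of~\eqref{eq:gR}, since $F$ is a $\gamma$-isometry on~$U$ and $\theta(U)\subseteq U$.
It preserves the last one, since it preserves the form $\langle y,d\theta\rangle$.
This proves~\eqref{d2}, and also~\eqref{d1} for every~$i$.
\end{proof}

\section{Removing the stabilization} \label{sec:destab}

This section is devoted to Theorem~\ref{theo:destab} and its corollary.
The manifold~$M$ is obtained by cutting and pasting the product of~$P$ with an arbitrary representative of~$\bb$.

\subsection{Metrics on a bordism}

The following lemma gives no control on the volume, and none will be needed.

\begin{lemma} \label{lem:bordism}
Let $W$ be a compact manifold whose boundary is the disjoint union of a closed manifold~$B$ and $q$ copies $B'_1,\dots,B'_q$ of a closed manifold~$B'$.
Let $g_B$ be a metric on~$B$ with $|K|\leq 1$.
Then there exist metrics $g_W$ on~$W$ and $g_{B'}$ on~$B'$ with $|K|\leq 2$ such that $g_W$ is a product near the boundary and induces $g_B$ on~$B$ and $g_{B'}$ on each~$B'_i$.
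\end{lemma}

\begin{proof}
Start with any metric on~$W$ which is a product near the boundary and induces $g_B$ on~$B$ and the same metric on all the~$B'_i$.
Multiply it by~$\lambda^2$, where $\lambda\geq 1$ is large enough to have $|K|\leq 1$.
Then attach to~$B$ a long collar $B\times[0,L]$ with the metric $dr^2+\varphi(r)^2g_B$.
Here, $\varphi$ decreases from~$\lambda$ to~$1$, is constant near both ends, and satisfies $|\varphi'|\leq 1$ and $|\varphi''|\leq 1$.
Every sectional curvature of this collar is a convex combination of $-\varphi''/\varphi$ and $(K_{g_B}-\varphi'^2)/\varphi^2$.
Hence it lies in $[-2,2]$.
\end{proof}

\subsection{Cutting and pasting}

\begin{proof}[Proof of Theorem~\ref{theo:destab}]
The equality $p_2[P]=2$ is Lemma~\ref{lem:p2}.
Let $\bb\in\OO_k(X)$ and $\e>0$.
Since $X$ is path-connected, we can represent~$\bb$ by a map $B'\to X$ with $B'$ connected and nonempty.
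By~\eqref{eq:seminorm}, there exist an integer $q\geq 2$, a map $B\to X$ representing~$q\,\bb$ and a metric~$g_B$ on~$B$ with $|K|\leq 1$ such that
\begin{equation} \label{eq:B}
\vol(B,g_B)\leq q\,(\Vert\bb\Vert_V+\e).
\end{equation}
Adding a small flat torus mapped to a point if necessary, we can assume that $B$ is nonempty.

There exists an oriented bordism $W\to X$ with
\[
\partial W=B\sqcup(-B'_1)\sqcup\dots\sqcup(-B'_q),
\]
where each $B'_i\to X$ is a copy of $B'\to X$.
Taking connected sums in the interior, we can assume that $W$ is connected.
Endow $W$ and~$B'$ with the metrics of Lemma~\ref{lem:bordism}.
Only now do we choose $\delta>0$, so that
\begin{equation} \label{eq:delta}
\delta\,\big(\vol(W)+\vol(B')\big)\leq\e .
\end{equation}

Apply Proposition~\ref{prop:domains} with these values of $q$ and~$\delta$.
Let $N=N_1$ and $Y=\partial N$, and let $E$ be the closure of $P\setminus(N_1\cup\dots\cup N_q)$.
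We identify each~$N_i$ with~$N$ through the given isometry.
The boundary of~$E$ is then formed of $q$ copies $Y_1,\dots,Y_q$ of~$Y$.
Define the closed $(k+8)$-manifold
\begin{equation} \label{eq:M}
M=(N\times B)\ \cup\ (Y\times W)\ \cup\ (E\times B').
\end{equation}
The first two pieces are glued along $Y\times B$.
The last two are glued by identifying $Y\times B'_i$ with $Y_i\times B'$ for every~$i$.
The projections onto the second factors, composed with the maps to~$X$, fit together into a map $M\to X$.

\medskip

Let us check that this map represents $[P]\times\bb$.
Attach $N\times W$ to the cylinder $P\times B'\times[0,1]$ by identifying $N\times B'_i$ with $N_i\times B'\times\{1\}$ for every~$i$, and straighten the corners.
The identifications $N\simeq N_i$ preserve the orientation, so the resulting manifold is oriented.
Its boundary consists of $P\times B'\times\{0\}$ and of the manifold~\eqref{eq:M}.
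The maps to~$X$ given by the factors $W$ and~$B'$ agree along the attaching region.
This is the desired bordism.

\medskip

Next, we show that $M$ is connected.
Fix a connected component~$B_1$ of~$B$.
To a component~$N^0$ of some $N_i\simeq N$, associate $N^0\times B_1$.
To a component~$Y^0$ of some $Y_i\simeq Y$, associate $Y^0\times W$.
To a component~$E^0$ of~$E$, associate $E^0\times B'$.
These subsets of~$M$ are connected.
Whenever $Y^0$ lies in the boundary of $N^0$ or~$E^0$, the associated subsets intersect.
Since $P$ is connected, they all lie in one component of~$M$.
Every component of~$N$ has a nonempty boundary, so the remaining components of $N\times B$ meet $Y\times W$.
Hence $M$ is connected.

\medskip

Finally, endow each piece of~\eqref{eq:M} with the product metric.
On both sides of a gluing hypersurface, the metric has the form $g_Y+dr^2+g_B$ or $g_Y+dr^2+g_{B'}$, where $g_Y$ is the metric induced on~$Y$.
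We thus obtain a smooth metric on~$M$ with $|K|\leq 2$.
Since $P$ contains $q$ disjoint copies of~$N$, we have $\vol(N)\leq v_0/q$.
By~\eqref{eq:B} and~\eqref{eq:delta},
\begin{align*}
\vol(M)&=\vol(N)\vol(B)+\vol(Y)\vol(W)+\vol(E)\vol(B')\\
&\leq v_0\,(\Vert\bb\Vert_V+\e)+\e .
\end{align*}
Mult0plying the metric by~$2$, we derive
\[
\MV(M)\leq 2^{(k+8)/2}\big(v_0\,\Vert\bb\Vert_V+(v_0+1)\,\e\big).
\]
As $\e$ is arbitrary, the theorem holds with $C_k=2^{(k+8)/2}\,v_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:destab}]
The upper bound is a consequence of Theorems~\ref{theo:destab} and~\ref{theo:equiv}.
For the lower bound, multiply~\eqref{eq:decomposition} by~$[P]$.
By Lemma~\ref{lem:product}, we obtain
\[
([P]\times\bb)_J=\sum_{|I|=|J|-2}p_J\big([P]\times Q_I\big)\;\bb_I .
\]
The class~$[P]$ is nonzero in the polynomial ring $\OO_*({\rm pt})\otimes\Q$, so multiplication by~$[P]$ is injective on this ring.
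Hence each~$\bb_I$ is a linear combination of the classes $([P]\times\bb)_J$, with coefficients independent of $X$ and~$\bb$.
We conclude with Proposition~\ref{prop:lower}.
\end{proof}

\section{Manifolds of small positive minimal volume} \label{sec:gap}

In this last section, we exhibit bordism classes of arbitrarily small positive semi-norm in every degree $k\geq 2$, and we prove Theorem~\ref{theo:main}.

\subsection{Classes of small semi-norm}

Integral homology classes of small positive simplicial volume were constructed in~\cite{HL} by means of stable commutator length.
We use a different construction, based on wreath products.
It applies to all degrees $k\geq 2$ at once and directly bounds the minimal volume semi-norm.

\begin{proposition} \label{prop:small}
For every $k\geq 2$, there exist positive constants $a_k$ and~$a'_k$ with the following property.
For every integer $n\geq 1$, there exist a path-connected space~$X$ and a class $\bb\in\OO_k(X)$ such that
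\[
\Vert\bb_\emptyset\Vert_\Delta\geq\frac{a_k}{n}\qquad\text{and}\qquad\Vert\bb\Vert_V\leq\frac{a'_k}{n}.
\]
\end{proposition}

\begin{proof}
Fix an oriented connected closed hyperbolic $k$-manifold $B_0=\Gamma\backslash\HH^k$.
By Lagrange interpolation, there exist integers $\lambda_1,\dots,\lambda_k$ and $\lambda>0$, depending only on~$k$, such that
\begin{equation} \label{eq:lagrange}
\sum_{l=1}^k\lambda_l\,\Theta(l)=\lambda\,\Theta'(0)
\end{equation}
for every polynomial~$\Theta$ of degree at most~$k$ with $\Theta(0)=0$.

Let $d=kn$.
Consider the wreath product $G=\Gamma^d\rtimes\mathfrak S_d$, where the symmetric group permutes the factors, and let $X=K(G,1)$.
For $S\subseteq\{1,\dots,d\}$, let $f_S:B_0\to X$ be induced by the homomorphism which sends $g\in\Gamma$ to the element of~$\Gamma^d$ with coordinates $g$ in~$S$ and $1$ outside~$S$.
Subsets of the same cardinality give conjugate homomorphisms, hence homotopic maps.
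For $1\leq j\leq d$, denote by ${\bf u}_j\in\OO_k(X)$ the class of $(B_0,f_S)$ with $|S|=j$.
Define
\[
\bb=\sum_{l=1}^k\lambda_l\,{\bf u}_l\qquad\text{and}\qquad\bb'=\sum_{l=1}^k\lambda_l\,{\bf u}_{ln}.
\]

\medskip

We claim that $\bb'-n\,\bb$ is a torsion class.
Let $\widetilde H$ be the rational homology of~$B_0$ in positive degrees.
The K\"unneth formula gives a decomposition
\[
H_*(B_0^d;\Q)=\bigoplus_{T\subseteq\{1,\dots,d\}}\widetilde H^{\otimes T}.
\]
Let ${\bf w}_T$ be the $T$-component of the image of~$[B_0]$ under the diagonal map.
This image has degree~$k$, so ${\bf w}_T=0$ unless $1\leq|T|\leq k$.
The diagonal is invariant under~$\mathfrak S_d$, and inner automorphisms of~$G$ act trivially in homology.
Hence the image of~${\bf w}_T$ in $H_k(X;\Q)$ depends only on $i=|T|$, and we denote it by~${\bf w}_i$.
Sending the coordinates outside~$S$ to the base point kills the summands with $T\not\subseteq S$ and fixes the others.
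Therefore,
\[
({\bf u}_j)_\emptyset=\sum_{i=1}^k\binom{j}{i}\,{\bf w}_i .
\]
The right-hand side is a vector-valued polynomial $\Theta(j)$ of degree at most~$k$ with $\Theta(0)=0$.
Applying~\eqref{eq:lagrange} to $\Theta(j)$ and to~$\Theta(nj)$, we obtain
\[
\bb'_\emptyset=\lambda\,n\,\Theta'(0)=n\,\bb_\emptyset .
\]
Since $B_0$ has constant curvature, its Pontryagin forms vanish.
So $\bb_I=\bb'_I=0$ for $I\neq\emptyset$, and the claim follows from Proposition~\ref{prop:thom}.

The class~$\bb'$ is represented by $\sum_l|\lambda_l|$ copies of~$B_0$ with suitable orientations.
By the claim,
\[
\Vert\bb\Vert_V=\frac{1}{n}\,\Vert\bb'\Vert_V\leq\frac{1}{n}\sum_{l=1}^k|\lambda_l|\,\vol(B_0),
\]
which is the second inequality.

\medskip

For the first one, let $G$ act on $(\HH^k)^d$ in the natural way and fix a point ${\bf o}=(o,\dots,o)$.
Denote by $V(x_0,\dots,x_k)$ the signed volume of the geodesic simplex of~$\HH^k$ with vertices $x_0,\dots,x_k$.
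This is an invariant cocycle, bounded by a constant~$\nu_k$ since $k\geq 2$, and the class it defines on~$B_0$ takes the value $\vol(B_0)$ on~$[B_0]$, see~\cite{Gro82}.
The formula
\[
c(g_0,\dots,g_k)=\sum_{i=1}^d V\big((g_0{\bf o})_i,\dots,(g_k{\bf o})_i\big)
\]
defines a $k$-cocycle on~$G$ with $\Vert c\Vert_\infty\leq d\,\nu_k$.
When $c$ is pulled back by~$f_S$, each coordinate in~$S$ contributes the volume cocycle of~$B_0$ and the other coordinates contribute zero.
Thus, $\langle[c],({\bf u}_j)_\emptyset\rangle=j\,\vol(B_0)$.
By~\eqref{eq:lagrange}, we derive $\langle[c],\bb_\emptyset\rangle=\lambda\,\vol(B_0)$.
Hence
\[
\Vert\bb_\emptyset\Vert_\Delta\geq\frac{\lambda\,\vol(B_0)}{k\,n\,\nu_k}. \qedhere
\]
\end{proof}

\subsection{Failure of the gap conjecture}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Let $k=m-8\geq 2$, and let $j$ and~$n$ be positive integers.
Take the class $\bb\in\OO_k(X)$ given by Proposition~\ref{prop:small} for the integer~$n$.
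Apply Theorem~\ref{theo:destab} to~$j\,\bb$ with $\e=j/n$.
We obtain an oriented connected closed $m$-manifold~$M$ and a map $f:M\to X$ representing $[P]\times j\,\bb$ such that
\[
\MV(M)\leq(C_k\,a'_k+1)\,\frac{j}{n}.
\]
By Lemmas~\ref{lem:product} and~\ref{lem:p2}, we have
\[
f_*\big(p_2(M)\cap[M]\big)=2j\,\bb_\emptyset .
\]
It follows from Propositions~\ref{prop:lower} and~\ref{prop:small} that
\[
\MV(M)\geq\frac{2a_k}{A_m}\,\frac{j}{n}.
\]
Given $t>0$, it remains to choose the rational number $j/n$ so that this lower bound lies between $t$ and~$2t$.
\end{proof}

\begin{remark}
For $t$ small, the manifolds of Theorem~\ref{theo:main} have vanishing Euler characteristic, Pontryagin numbers, simplicial volume and minimal volume entropy, by the isolation results recalled in the introduction.
What keeps their minimal volume positive is the class $p_2(M)\cap[M]$ of degree $m-8$.
Unlike the fundamental class, it obeys no isolation theorem.
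\end{remark}

\begin{remark}
The bound $m\geq 10$ has two sources.
The manifold~$P$ has dimension~$8$, and the simplicial volume vanishes in degree one.
Our argument leaves Conjecture~\ref{conj:gap} open for $5\leq m\leq 9$.
Since it relies on bounded cohomology, it also leaves it open for simply connected manifolds.
Finally, Theorem~\ref{theo:main} produces every positive value only up to a multiplicative constant.
We do not know whether the minimal volumes of connected closed $m$-manifolds are dense in $[0,\infty)$ for $m\geq 10$.
\end{remark}

\end{document}
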